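\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\step}[1]{\smallskip\noindent{\em #1.}}

\begin{document}
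\title[Exponential mixing and stable Bernoulliness]{Exponential mixing and stable Bernoulliness in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that exponential mixing, and hence the Bernoulli property, holds on an open and dense set of $C^\infty$ volume preserving partially hyperbolic diffeomorphisms. No assumption is made on the center bundle.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Historical context}
Throughout, $M$ is a closed connected manifold of dimension $d$ with a smooth probability volume $m$. A diffeomorphism $f$ preserving $m$ is {\em Bernoulli} if it is measurably isomorphic to a Bernoulli shift. It is {\em exponentially mixing} if there are $C,c>0$ such that
\begin{equation}\label{eq.mixing}
\Big|\int F\cdot G\circ f^n\,dm-\int F\,dm\int G\,dm\Big|\le Ce^{-cn}\|F\|_{C^1}\|G\|_{C^1}
\end{equation}
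for all $F,G\in C^1(M)$ and $n\ge0$. Dolgopyat, Kanigowski and F.~Rodriguez Hertz \cite{DKRH} proved that an exponentially mixing volume preserving $C^2$ diffeomorphism is Bernoulli.

Conservative $C^2$ Anosov diffeomorphisms have both properties \cite{Bow}, and much work has gone into finding out what survives when a center direction is allowed. Pugh and Shub \cite{PS96} conjectured that ergodicity holds on an open and dense set of conservative partially hyperbolic diffeomorphisms. This was proved for one-dimensional center by F.~Rodriguez Hertz, J.~Rodriguez Hertz and Ures \cite{HHU}, and in the $C^1$ topology by Avila, Crovisier and Wilkinson \cite{ACW}. N\'u\~nez and J.~Rodriguez Hertz \cite{NRH} looked for mechanisms that give the stronger conclusion of stable Bernoulliness. They showed that, $C^1$-generically in dimension 3, a minimal expanding foliation is such a mechanism.

In \cite{ACW,NRH} the Bernoulli property comes from nonzero Lyapunov exponents. These are produced by perturbations that are small only in the $C^1$ topology, and no rate of mixing is obtained. Concerning rates, DeWitt and Dolgopyat proposed the following strengthening of the Pugh--Shub conjecture.

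\begin{conjecture}[\cite{DD24}]\label{conj}
An open and dense set of volume preserving partially hyperbolic diffeomorphisms is exponentially mixing.
\end{conjecture}

We prove it in the smooth category. Let $\PH^\infty_m(M)$ be the space of $C^\infty$ partially hyperbolic diffeomorphisms preserving $m$, with the $C^\infty$ topology.

\begin{maintheorem}\label{teo.main}
There is an open and dense subset of $\PH^\infty_m(M)$ whose elements are exponentially mixing and Bernoulli. Each of them has, for some finite $k$, a neighborhood in $\diff^k_m(M)$ in which \eqref{eq.mixing} holds with uniform constants.
\end{maintheorem}

The center may have any dimension. It need not be bunched or integrable, and its exponents may vanish or have both signs. Two limitations should be kept in mind. The integer $k$ depends on the diffeomorphism, so we do not settle Conjecture \ref{conj} in a prescribed finite regularity. Also, stability refers here to $C^k$ perturbations, whereas \cite{NRH} allows $C^1$ perturbations.

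\subsection{Related results}
Theorem \ref{teo.main} is deduced from a criterion (Theorem \ref{teo.criterion}) that applies to an individual diffeomorphism. Its proof shows that a function of the past and a function of the future are almost orthogonal at high frequencies (Proposition \ref{prop.bilinear}). A renewal argument turns this into \eqref{eq.mixing}. Accessibility is not used.

Exponential mixing was known for special classes, among them systems with mostly contracting center \cite{Dol00}, compact group extensions \cite{Dol02}, and many Anosov flows \cite{Dol98,Tsu18,TZ}. The result closest to our criterion is due to Carrasco, Obata, Saghin and Yang \cite{COSY}. They obtain exponential mixing, up to a period, when the center is two-dimensional, bunched and expanding on average, under a gap condition that excludes zero exponents. Cooper \cite{Coo} proves stable ergodicity in a similar setting. Their hypothesis concerns center vectors transported by holonomies. Without bunching such holonomies may not exist, and we test all polynomial sections instead. For independent random compositions, zero exponents were treated in \cite{DD25,DDZ}.

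Several ideas are borrowed. Perturbation by many independent local vector fields was used by Tsujii \cite{Tsu05,Tsu18}. That the roughness of one invariant bundle along the opposite foliation yields non-integrability is the idea of the templates of \cite{Tsu18,TZ,EPZ}. That zero exponents can replace center bunching appears in \cite{ABW}. Our use of Taylor polynomials follows Yomdin \cite{Yom}. Lemma \ref{lem.rough2} is related to the additive energy bounds of \cite{DZ}, and Lemma \ref{lem.decoupling} to the Alon--Roichman theorem \cite{AR}.

\section{Basic concepts}\label{section.concepts}

A diffeomorphism $f$ is {\em partially hyperbolic} if there are a metric and an invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\neq0$, such that
$$|Df\,v^s|<\min(1,|Df\,v^c|)\le\max(1,|Df\,v^c|)<|Df\,v^u|$$
for unit vectors $v^*\in E^*$ at the same point. We write $E^{cs}=E^s\oplus E^c$ and $d_u=\dim E^u$.

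Theorem \ref{teo.main} is local, so we fix a partially hyperbolic diffeomorphism, thin cones around its bundles $E^u$ and $E^s$, and a small $C^1$-neighborhood $\U\subset\diff^2_m(M)$ of it. Maps in $\U$ send the unstable cone strictly into itself, and their inverses do so for the stable cone. A number $\theta<1$ bounds, with room to spare, their rates of contraction and domination. Derivatives are computed in a fixed finite atlas of relatively compact charts in which $m$ is Lebesgue measure. We fix $L\ge1$ so large that, on $C^2$-bounded subsets of $\U$, all exterior powers $\bigwedge^jDg^{\pm n}(x)$ have norm at most $e^{Ln}$ and Lipschitz constant at most $Ce^{Ln}$. Everything said about the unstable direction has a stable counterpart, obtained by reversing time.

Fix a small $\alpha>0$. An {\em $(r,k)$-disc} is a map $\sigma$ from the ball $B_{3r}\subset\R^{d_u}$ to $M$, tangent to the unstable cone, such that the singular values of $D\sigma$ lie in $[\frac12,2]$ and $\|D^i\sigma\|\le\alpha r^{1-i}$ for $2\le i\le k$. We denote by $m_\sigma$ the image of normalized Lebesgue measure on $B_r$. A section $w$ of $\bigwedge^jTM$ along $\sigma$ is {\em admissible} if $|w|\ge r$ and $\|D^iw\|\le r^{-i}$ for $0\le i\le k$. The next lemma collects the usual graph transform and distortion estimates \cite{HPS,PSi}.

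\begin{lemma}\label{lem.discs}
Let $g$ range over a $C^{k+1}$-bounded subset of $\U$, $k\ge2$. There are $r_k\in(0,\frac12)$ and $C_k$ such that the following holds, where $(r_k,k)$-discs are called {\em unit discs}. Let $\sigma$ be an $(r,k)$-disc, $r\le r_k$, and let $n\ge C_k\log(1/r)$.

Each point of $g^n\sigma(B_{2r})$ is the center of a unit disc $\sigma'$ contained in $g^n\sigma(B_{3r})$. The map $\sigma^{-1}g^{-n}\sigma'$ has distortion and $C^k$ norm at most $C_k$, and $g^n_*m_\sigma$ is at most $C_k$ times an average of measures $m_{\sigma'}$. If $r=r_k$, the derivatives of orders $1,\dots,k$ of $g^{-i}\sigma'$ are at most $C_k\theta^i$ for $0\le i\le n$.
\end{lemma}

An invariant probability is a {\em $u$-Gibbs measure} if its conditional measures on unstable leaves are absolutely continuous. We recall three facts \cite{PSi}, \cite[Chapter 11]{BDV}. Ergodic components of $u$-Gibbs measures are $u$-Gibbs. The set of $u$-Gibbs measures is upper semicontinuous in the $C^2$ topology. Finally, if $g_i\to f$ in $C^2$, $N_i\to\infty$, and $\nu_i\le Cm_{\sigma_i}$ are probabilities on unit discs, then all limits of $\frac1{N_i}\sum_{n<N_i}(g_i^n)_*\nu_i$ are $u$-Gibbs for $f$. Arguing by contradiction, the last fact gives:

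\begin{lemma}\label{lem.birkhoff}
Suppose that $m$ is the only $u$-Gibbs measure of $f$. Given a continuous $\psi$ and $\eps>0$, for all large $N$, all $g$ that are $C^2$-close to $f$ and all unit discs $\sigma$,
$$m_\sigma\Big\{\Big|\frac1N\sum_{n<N}\psi\circ g^n-\int\psi\,dm\Big|>\eps\Big\}<\eps .$$
\end{lemma}

We also use the absolute continuity of Pesin manifolds \cite{PS89,BP}. Suppose that $-\chi<0$ is almost everywhere not an exponent of $g$. Then the points whose orbits approach that of $x$ faster than $e^{-\chi n}$ form, for almost every $x$, a manifold $W^-(x)$. For a measurable partition into open pieces of these manifolds, the conditional measures of $m$ have densities $\mathsf d$ with
\begin{equation}\label{eq.density}
\frac{\mathsf d(y)}{\mathsf d(x)}=\prod_{i\ge0}\frac{\operatorname{Jac}(Dg|TW^-)(g^iy)}{\operatorname{Jac}(Dg|TW^-)(g^ix)} .
\end{equation}

The {\em Remez inequality} says that a nonzero polynomial $Q$ of degree at most $k$ on a ball satisfies $|Q|\le\tau\sup|Q|$ on a proportion at most $C_k\tau^{1/k}$ of the ball. We write $\partial_h\varphi(x)=\varphi(x+h)-\varphi(x)$.

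A {\em polynomial curve of radius $r$ and degree $k$} is a curve $\sigma:[-r,r]\to M$ that is polynomial of degree at most $k$ in a chart, is tangent to the closed unstable cone, has speed in $[\frac13,3]$, and has higher derivatives at most $r^{-1/2}$. Again $m_\sigma$ denotes the normalized parameter measure.

\begin{definition}\label{def.slow}
We say that $f$ has {\em no slow sections} if there is $A$ such that, for every large $k$, the following holds for infinitely many $N$. Put $r=e^{-N/\sqrt k}$. For every polynomial curve $\sigma$ of radius $r$ and degree $k$, every $j$, and every polynomial section $w$ of $\bigwedge^jTM$ along $\sigma$ of degree at most $k$ with $\sup|w|=1$,
\begin{equation}\label{eq.slow}
m_\sigma\big\{|Df^Nw|\le r^A\,\|{\textstyle\bigwedge^j}Df^N\|\big\}<1/N .
\end{equation}
\end{definition}

For fixed $A,k,N$, condition \eqref{eq.slow} is $C^1$-open, since the pairs $(\sigma,w)$ form a compact set and the left side is upper semicontinuous.

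\section{Stable Bernoulliness criterion}\label{section.criterion}

\begin{theorem}\label{teo.criterion}
Let $f\in\U$ be a $C^\infty$ diffeomorphism such that:
\begin{enumerate}
\item all powers $f^n$, $n\ge1$, are ergodic, and $m$ is the only $u$-Gibbs measure of $f$ and of $f^{-1}$;
\item neither $f$ nor $f^{-1}$ has slow sections.
\end{enumerate}
Then, for some $k$, \eqref{eq.mixing} holds with uniform constants in a neighborhood of $f$ in $\diff^k_m(M)$.
\end{theorem}

In this section $g$ belongs to a neighborhood of $f$. We shall shrink it, and raise its order of differentiability, finitely many times. Let $\lambda_1\ge\dots\ge\lambda_d$ be the exponents of $(f,m)$ and $\Lambda_j=\lambda_1+\dots+\lambda_j$. Suppose that $p$ exponents are positive and $q\ge0$ vanish. Put $\chi^+=\lambda_p$ and $\chi^-=-\lambda_{p+q+1}$, and let $\Gamma$ be the least gap in the set $\{0,\lambda_1,\dots,\lambda_d\}$. The letters $K$ and $\beta$ stand for large and small positive constants that depend only on $f$.

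\subsection{Large deviations}

\begin{lemma}\label{lem.ld}
For each $\eps>0$ there are $k,C,c>0$ such that the following holds for $g$ $C^{k+1}$-close to $f$. If $w$ is an admissible section of $\bigwedge^jTM$ along an $(r,k)$-disc $\sigma$, $r\le r_k$, and $n\ge1$, then
$$|Dg^nw|\ge e^{(\Lambda_j-\eps)n}\qquad\text{and}\qquad\|{\textstyle\bigwedge^j}Dg^n\|\le e^{(\Lambda_j+\eps)n}$$
outside a set of $m_\sigma$-measure $r^{-C}e^{-cn}$.
\end{lemma}

\begin{proof}
It suffices to obtain $K\eps$ in place of $\eps$, and we may assume that $n$ is much larger than $\log(1/r)$. Choose $k$ large, then $N$ large with \eqref{eq.slow} valid near $f$, and put $\varrho=e^{-N/\sqrt k}$. Let $t_i=t_0+iN$, where $t_0$ is one of the first $N$ integers above $C_k\log(1/r)$.

\step{Rare events} Fix $s$ with $\theta^s<e^{-5L}$. Let $\Omega_i\subset\sigma(B_r)$ be sets such that, in each unit disc contained in $g^{t_i}\sigma$, the $\theta^{sN}$-neighborhood of $g^{t_i}\Omega_i$ has measure at most $\zeta$. We claim that, if $\zeta$ is small in terms of $\eps$ and $k$, the points lying in more than $\eps h$ of the sets $\Omega_0,\dots,\Omega_{h-1}$ have measure at most $Ce^{-h}$.

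Indeed, let $i_1<i_2<\dots$ have gaps larger than $s$, and let $Z=\bigcap_l\Omega_{i_l}$. Let $Z_l$ be the preimage of the $r_k/10$-neighborhood of $g^{t_{i_l}}Z$ inside $g^{t_{i_l}}\sigma$. Consider the unit discs centered at a maximal $r_k/10$-separated subset of $g^{t_{i_l}}Z$. Bounded distortion on them gives $\operatorname{vol}Z_{l+1}\le C\zeta\operatorname{vol}Z_l$, with $C$ depending only on $k$. So the measure in question is at most $C2^h(C\zeta)^{\eps h/(s+1)-1}$, and the claim follows.

\step{Sections are usually almost polynomial} Given $y$, consider $w_i=Dg^{t_i}w$ on the unit disc centered at $y_i=g^{t_i}y$. Let $\bar b_i$ be its $C^k$ norm, and let $b_i=\max_{l\le k}\varrho^l\sup_{B_{2\varrho}}\|D^lw_i\|$. By Lemma \ref{lem.discs} and the Leibniz rule,
$$b_i\le\bar b_i\le (C_kN)^{k+1}e^{LN}b_{i-1}\le e^{(L+1)N}b_{i-1}.$$
Call $i$ {\em flat} for $y$ if $b_i\le e^{-\sqrt kN/2}\bar b_i$. We have $b_h\ge|w_h(y_h)|\ge e^{-LNh}r^Cb_0$. Hence at most $(Kh+C\log(1/r))/\sqrt k\le\eps h$ of the first $h$ indices are flat.

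Let $\Omega_i$ be the set of $y$ for which $i$ is not flat and
$$|Dg^Nw_i(y_i)|<\varrho^{A+2}\|{\textstyle\bigwedge^j}Dg^N(y_i)\|\,|w_i(y_i)| .$$
For $y\in\Omega_i$, the section $w_i/b_i$ is $Ce^{-\sqrt kN/2}$-close on $B_{2\varrho}$ to a polynomial of size comparable to $1$. Cover $B_\varrho$ by parallel segments of length $2\varrho$. By the Remez inequality, $\sup|w_i|\ge\varrho b_i$ on all but a proportion $C\varrho^{1/k}$ of them. On each such segment, apply \eqref{eq.slow} to the Taylor polynomials of the curve and of the section. The Taylor errors and displacements of size $\theta^{sN}$ are negligible during $N$ iterates. Hence the $\theta^{sN}$-neighborhood of $g^{t_i}\Omega_i$ fills a proportion at most $C/N$ of $B_\varrho$. Covering $g^{t_i}\Omega_i$ by such balls with bounded overlap, we see that the claim applies to the $\Omega_i$.

\step{Conclusion} Let $\psi=\frac1N\log\|\bigwedge^jDf^N\|$. For $N$ large, $|\int\psi\,dm-\Lambda_j|\le\eps$. Outside a set of exponentially small measure, we have shown that $\log|Dg^nw|\ge N\sum_{t_i<n}\psi(y_i)-K\eps n$. By submultiplicativity, $\log\|\bigwedge^jDg^n\|\le N\sum_{t_i<n}\psi(y_i)+K\eps n$. Averaging over $t_0$ turns these sums into a Birkhoff sum of $\psi$. That sum is controlled by Lemma \ref{lem.birkhoff} and the claim, applied with a larger block length.
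\end{proof}

\subsection{Regular points}
Fix a small $\eps$ and a large $n$. Put $\delta=e^{-n}$, $\langle i\rangle=\max(n,i)$ and $y_i=g^iy$. A point $y$ is {\em forward regular} if
$$\Big|\log\|{\textstyle\bigwedge^j}Dg^{i'-i}(y_i)\|-(i'-i)\Lambda_j\Big|\le\eps\langle i'\rangle\qquad\text{for all $j$ and }0\le i\le i' .$$
It is {\em backward regular} if it is forward regular for $g^{-1}$. The condition is automatic when $i'-i\le\eps\langle i'\rangle/2L$. So Lemmas \ref{lem.discs} and \ref{lem.ld} give $c=c(\eps)>0$ such that, for all unit discs,
\begin{equation}\label{eq.regular}
m_\sigma\{y\text{ is not forward regular}\}\le\delta^{c}.
\end{equation}

\begin{lemma}\label{lem.filtration}
Let $y$ be forward regular and $\lambda_j>\lambda_{j+1}$. There are invariant subspaces $V_j(y_i)$ of codimension $j$ such that $Dg^{i'-i}(y_i)$ has norm at most $e^{\lambda_{j+1}(i'-i)+K\eps\langle i'\rangle}$ on $V_j$, and conorm at least $e^{\lambda_j(i'-i)-K\eps\langle i'\rangle}$ on $TM/V_j$. If $y'$ is also forward regular, then $d(V_j(y),V_j(y'))\le\delta^{-K\eps}d(y,y')^\beta$.
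\end{lemma}

\begin{proof}
Let $A=Dg^{i'-i}(y_i)$ and $\mu=\eps\langle i'\rangle$. The singular values of $A$ are $e^{\lambda_l(i'-i)\pm2\mu}$. Take $K'=24/\Gamma$ and a much larger $K''$. Suppose that
\begin{equation}\label{eq.fast}
|Av|>e^{\lambda_{j+1}(i'-i)+K''\mu}|v| .
\end{equation}
Then $i'-i\ge K''\mu/2L$. So the second singular value of $\bigwedge^jA$ is at most $e^{-6\mu}$ times the first. Also, $Av$ makes an angle $O(e^{-(K''-2)\mu})$ with the image $H$ of the $j$ most expanded directions. Let $t=\lceil K'\mu\rceil$ and $B=Dg^t(y_{i'})$. Regularity gives $\|\bigwedge^jBA\|\ge e^{-5\mu}\|\bigwedge^jB\|\,\|\bigwedge^jA\|$. Thus $B$ expands volume on $H$ by at least $\frac12e^{-5\mu}\|\bigwedge^jB\|$. Dividing by $\|\bigwedge^{j-1}B\|$, its conorm on $H$ is at least $e^{\lambda_jt-10\mu}$. It follows that $|BAv|\ge e^{(\lambda_{j+1}+\Gamma/2)t}|Av|$, and \eqref{eq.fast} holds at time $i'+t$. Iterating, $v$ grows at rate at least $\lambda_{j+1}+\Gamma/3$ beyond a time that depends only on $\langle i'\rangle$.

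Let $V_j(y)$ be a limit of the spans of the $d-j$ least expanded directions of $Dg^l(y)$ as $l\to\infty$. By the above, no vector in an image of $V_j(y)$ satisfies \eqref{eq.fast}. This is the first bound. The second is the same argument for the annihilator of $V_j$ and the dual cocycle.

Finally, for a unit vector $v\in V_j(y')$ the two bounds give
$$d(v,V_j(y))\le e^{K\eps\langle i\rangle}\big(e^{-\Gamma i}+e^{2Li}d(y,y')\big).$$
Choose $i$ to balance the two terms.
\end{proof}

We put $V_0=TM$ and $E^-=V_{p+q}$. At backward regular points, $E^+$ denotes the analogous $p$-dimensional space for $g^{-1}$.

\begin{lemma}\label{lem.stable}
Given $k$, the following holds for $n$ large and $g$ $C^{k+1}$-close to $f$. Through each forward regular $y$ passes a local stable manifold, which is the graph of a map $\gamma$ over the ball of radius $\delta^{K\eps}$ in $E^-(y)$, with $\|D^l\gamma\|\le\delta^{-K\eps(l-1)}$ for $1\le l\le k$. On it, $g^i$ contracts distances by $e^{-\chi^-i+K\eps\langle i\rangle}$. Its points are forward regular with $K\eps$ in place of $\eps$, and it is tangent to $E^-$.

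The logarithm of \eqref{eq.density} is $\delta^{-K\eps}$-Lipschitz along it. This logarithm changes by at most $\delta^\beta$ if $x$ and $y$ are moved by $\delta^{1/2}$ to another such manifold.
\end{lemma}

\begin{proof}
This is the stable manifold theorem, and we only track the constants. On $E^-(y_i)$ use the norm $\sum_{l\ge0}e^{(\chi^--K\eps)l}|Dg^lv|$. On its orthogonal complement, identified with $TM/E^-$, use $\sum_{l\le i}e^{-K\eps l}|Dg^{-l}v|$. By Lemma \ref{lem.filtration}, these are within a factor $e^{K\eps(n+i)}$ of the given norms. Multiply the second norm, and then both, by factors of this form. The successive local maps become $C^k$-close to block diagonal linear maps. The first block has norm at most $e^{-\chi^-+K\eps}$, and the second has conorm at least $e^{-K\eps}$. The Hadamard--Perron theorem \cite{HPS,BP} gives invariant graphs at all the $y_i$, with the stated bounds.

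To check regularity of another point of the graph on a time interval $[i,i']$, discard the times below $K\eps\langle i'\rangle$. After that the two orbits are $e^{-10\eps\langle i'\rangle}$-close, and a telescoping sum compares the two cocycles. The assertions on \eqref{eq.density} follow because its terms converge exponentially and $E^-$ is H\"older continuous.
\end{proof}

From now on ``regular'' includes the points of these manifolds. This only changes $K$ and $\beta$.

\subsection{Roughness along stable leaves}
In exterior products, a subspace stands for its unit multivector.

\begin{lemma}\label{lem.rough1}
There are $k_1,C_1,c_1>0$, independent of $\eps$, with the following property. Let $0<\kappa<1$, let $\eps$ be small in terms of $\kappa$, and let $W$ be an admissible section of $\bigwedge^{d-p}TM$ along a stable $(r,k_1)$-disc. The points $y$ of the disc that are $\delta^{1/3}$-close to a backward regular $x$ with $|W(y)\wedge E^+(x)|\le\delta^{\kappa/3}$ have measure at most $r^{-C_1}\delta^{c_1\kappa}$.
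\end{lemma}

\begin{proof}
Let $\Lambda'$ be the top exponent of $\bigwedge^{d-p}Df^{-1}$, and let $i=\lfloor\kappa n/12L\rfloor$. At such a point, $W$ is $C\delta^{\kappa/3}$-close to a bounded sum of multivectors with a factor in $E^+(x)$. So Lemma \ref{lem.filtration} gives $|Dg^{-i}W(y)|\le e^{(\Lambda'-\Gamma)i+K\eps n}+Ce^{-3Li}$. Apply Lemma \ref{lem.ld} to $f^{-1}$, with $\Gamma/2$ in place of $\eps$.
\end{proof}

In one case we need more, but only for the uniform bundle $E^u$. The complements of $E^{cs}(y)$ in $T_yM$ form an affine space, with origin $E^{cs}(y)^\perp$. By domination, $Dg^i$ acts on these spaces by affine maps whose linear parts have norm at most $C\theta^i$. By the $C^r$ section theorem \cite{HPS}, $E^{cs}$ is uniformly $C^k$ along stable leaves. Consider a curve $\sigma$ in a stable leaf, and affine functions $\zeta_x=S_x+Z_x$ on the spaces over $\sigma(x)$, with constant part $S_x$ and linear part $Z_x$. Put
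$$\cT(x)=\zeta_x\big(E^u(\sigma(x))\big).$$

\begin{lemma}\label{lem.rough2}
There is $K_0$ such that for each $j\ge1$ there are $k,c>0$ with the following property for $g$ near $f$. Let $\ell$ be small, and let $\sigma,\zeta$ be defined on $[-j-1,j+1]$, with $|\sigma'|\ge\ell$, $\|\sigma'\|_{C^{k-1}}\le\ell^{1/2}$, $|Z|\ge\ell$ and $\|\zeta\|_{C^k}\le1$. Then for $\tau\le\ell^{K_0}$,
$$\operatorname{Leb}\big\{(x,h)\in[-1,1]^{j+1}:|\partial_{h_1}\cdots\partial_{h_j}\cT(x)|\le\tau\big\}\le\tau^c .$$
\end{lemma}

\begin{proof}
\step{A lower bound} Let $k$ be large. Given $r_0>0$, there is $c_0>0$ such that, for $g$ near $f$ and any $\sigma,\zeta$ on $[0,1]$ with bounded $C^k$ norms,
\begin{equation}\label{eq.nonvanishing}
\sup|\zeta|\,|\sigma'|\ge r_0\quad\Longrightarrow\quad\sup|\cT|\ge c_0 .
\end{equation}
To see this, write $\zeta(H)=(W\wedge H)/(E^{cs}\wedge H)$, with $W$ a $C^k$ section of $\bigwedge^{d-d_u}TM$. Take a very large $N'$ for which $g^{-1}$ satisfies \eqref{eq.slow}, and let $c_0=e^{-\sqrt kN'}$. If $|\cT|<c_0$ everywhere, domination gives $|Dg^{-N'}W|\le C\theta^{N'}\|\bigwedge^{d-d_u}Dg^{-N'}\|$. Near a point where $|\zeta||\sigma'|\ge r_0$, the Taylor polynomials of $\sigma$ and $W$ then violate \eqref{eq.slow}.

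\step{Renormalization} Parametrize an interval $I$ affinely by $[0,1]$. The {\em size} of $g^{-i}\sigma|I$ is the $C^{k-1}$ norm of its derivative. Below a small threshold $s_k$, the size grows at most by a factor $2e^L$ per iterate. Let $i(I)$ be the last time before it first exceeds $s_k$. Pull $\zeta$ back to $g^{-i(I)}\sigma|I$, which does not change $\cT$. For the pulled back function, put
$$\cN(I)=\sup|D^kS|+\|Z\|_{C^k}.$$
Let $\omega(I)$ be the uniform distance from $\cT|I$ to the polynomials of degree less than $k$. Clearly $\omega(I)\le C\cN(I)$.

Suppose that $I'\subset I$ has relative length $\varrho$. After $i$ further iterates, the curve over $I'$ has size at most $\min(1,\varrho(2e^L)^i)$, and $\|Z\|_{C^k}\le C\theta^{i/2}\cN(I)$. Each iterate adds to $S$ the value of $Z$ on a smooth function along the leaf. Each derivative of this term gains a factor $\varrho$ or a factor comparable to the size. Summing over $i$,
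\begin{equation}\label{eq.decayN}
\cN(I')\le C_k\varrho^\beta\cN(I).
\end{equation}

Fix a large $N$ with $e^N$ an integer. Let $I^\circ$ be $I$ without a proportion $e^{-N}/4$ at each end. Call $I$ {\em good} if $\omega(I^\circ)\ge c_2\cN(I)$, where $c_2$ is very small. Suppose that $I$ is not good, and let $P$ be the best approximation of $\cT$ on $I^\circ$. Then $\|\zeta-P\|_{C^k}\le C\cN(I)$. By \eqref{eq.nonvanishing}, the renormalized objects satisfy $|\zeta-P|\,|\sigma'|\le e^{-2kN}\cN(I)$ on $I^\circ$. If $I'\subset I$ has relative length $e^{-N}$, one of $|\zeta-P|/\cN(I)$ and $|\sigma'|$ is therefore at most $e^{-kN}$ on a third of $I'$. By the inequalities of Taylor and Remez, either $\cN(I')\le e^{-kN/2}\cN(I)$, or $i(I')-i(I)\ge kN/K$.

Take $D$ nested intervals with successive ratios $e^{-N}$, starting at unit length, where $DN\ge\log(1/\ell)$. Along them $\cN$ decreases, by \eqref{eq.decayN}, and $i(\cdot)$ increases. The last one has $i(I)\le KDN$, since lengths expand, and hence
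\begin{equation}\label{eq.lowerN}
\cN(I)\ge e^{-KDN}.
\end{equation}
So at most $KD/k$ of these intervals are not good. We fix $k\ge2^{j+1}K$.

\step{Porosity} Write $\Phi=\partial_{h_1}\cdots\partial_{h_j}\cT=\sum_v\pm\cT\circ l_v$, where $l_v(x,h)=x+v\cdot h$ and $v\in\{0,1\}^j$. Subdivide the cube repeatedly with ratio $e^{-N}$. Call a cube $Q$ good if all the intervals $l_v(Q)$ are good. Every point lies in good cubes for at least half of the first $D$ generations.

For $v'\ne v$ there is a direction on which $l_{v'}=0$ and $l_v=1$. Taking $k$ differences of $\Phi$ in these directions isolates the $k$-th difference of $\cT\circ l_v$. Whitney's inequality bounds $\omega$ by the $k$-th differences. So $\sup_Q|\Phi|\ge c\max_v\cN(l_vQ)$ if $Q$ is good. By \eqref{eq.decayN}, on subcubes of small fixed relative size, $\Phi$ differs from a polynomial of degree less than $k$ by much less than this. Hence there is $D_0$ such that each good $Q$ contains a cube, $D_0$ generations below it, on which $|\Phi|\ge\frac c2\max_v\cN(l_vQ)$ everywhere.

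The points that avoid all these subcubes during $D$ generations have measure at most $Ce^{-cD}$. This is seen by conditioning successively on the generations in one residue class modulo $D_0$. By \eqref{eq.lowerN}, these points include the set $\{|\Phi|\le e^{-2KDN}\}$. The lemma follows.
\end{proof}

\subsection{Past and future at high frequencies}
Let $S_\delta=\sum_j\varphi_j\cdot(\vartheta^0_\delta*\,\cdot\,)$. Here $\{\varphi_j\}$ is a partition of unity for the atlas, $\vartheta^0$ is a smooth probability density on the unit ball, and $\vartheta^0_\delta=\delta^{-d}\vartheta^0(\cdot/\delta)$. Let
$$\cF_t=\{F:M\to\R\ :\ \|F\|_{L^2}\le1,\ \|F\|_{C^1}\le e^t\}.$$

\begin{proposition}\label{prop.bilinear}
There are $C,c,L_*>0$ such that the following holds for $g$ near $f$ and all $\delta=e^{-n}$. If $t,t'\ge1$, $F\in\cF_t$, $G\in\cF_{t'}$, $l\ge L_*t$ and $l'\ge L_*t'$, then
$$\big|\langle(1-S_\delta)(G\circ g^{l'}),F\circ g^{-l}\rangle\big|\le C\big(\delta^c+e^{-c\min(l,l')}\big).$$
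\end{proposition}

\begin{proof}
Put $a=F\circ g^{-l}$ and $b=G\circ g^{l'}$. If $n\ge(L+2)\min(l,l')$, the bound follows from the $C^1$ norm of $a$ or of $b$. By telescoping, it suffices to prove for large $n\le(L+2)\min(l,l')$ that
\begin{equation}\label{eq.goal}
\Big|\iint\varphi_j(x)\,a(x)\,\vartheta_\delta(x-y)\,b(y)\,dx\,dy\Big|\le\delta^c ,
\end{equation}
where $\vartheta$ is a fixed smooth compactly supported function of integral zero. The cutoff can be moved from $x$ to $y$ at a cost $O(\delta)$, so \eqref{eq.goal} is symmetric under time reversal.

Let $\chi^s\ge\chi^-$ and $\chi^u\ge\chi^+$ be the least absolute values of the exponents of $f$ in $E^s$ and in $E^u$. By symmetry we may assume that $\chi^+\le\chi^-$, and that either $\chi^+<\chi^s$, or $\chi^+=\chi^-=\chi^s=\chi^u$. In the latter case, called {\em resonant}, we have $E^+=E^u$ and $V_p=E^{cs}$.

We choose a small $\kappa$, then a much smaller $\eps$, and put
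$$R=\delta^{1-\kappa},\quad n_0=\Big\lceil\frac{\log(1/R)}{\chi^+}\Big\rceil,\quad n_1=\Big\lfloor\frac n{100L}\Big\rfloor,\quad r_*=\delta^{K_1\eps},\quad r=\delta^{K_2\eps},$$
with $K\ll K_1\ll K_2$. We write $X\lesssim Y$ for $X\le\delta^{-O(\eps)}Y$, where the implied constant does not depend on $\eps$. A factor $\delta^\beta$ absorbs any bounded power of $R/\delta$.

\step{Step 1: exactly invariant functions} Split \eqref{eq.goal} by a partition of unity into balls of radius $r$, with cutoffs $\varphi$. Near each ball, the local stable manifolds of the forward regular points give a family of disjoint {\em stable pieces}. Likewise we have {\em unstable pieces}.

On balls of radius $e^{-t}$ the function $F$ varies by at most $2$. So Lemma \ref{lem.discs} shows that $g^i_*(F^2m)$ is at most $C$ times an average of unit disc measures when $i\ge l/2$, if $L_*$ is large. In particular, \eqref{eq.regular} applies to $a^2m$ and its small translates. In the same way, its backward version applies to $b^2m$. By the Cauchy--Schwarz inequality we may therefore set $b=0$ off the stable pieces, and $a=0$ off the unstable pieces, at a total cost $\delta^{c(\eps)}$. On a piece, the corresponding function oscillates by at most $\delta^\beta$, so we may also make it constant there.

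At the same cost we discard the balls that contain no backward regular $x$ with $g^{-n_1}x$ forward regular. For such an $x$ and $i\le n_1$, the map $Dg^{-i}$ has conorm at least $\delta^{K\eps}$ on $V_p(x)$, and norm at most $\delta^{-K\eps}e^{-\chi^+i}$ on $E^+(x)$. Taking $i$ to be a large multiple of $\eps n$ shows that these spaces make an angle at least $\delta^{K\eps}$. By H\"older continuity this holds throughout the ball. We extend $E^+$ to the ball by its value at a nearest point of an unstable piece, or by $E^u$ in the resonant case.

There are $\lesssim1$ balls. So it suffices to bound the contribution of each by $\delta^{c}$, with $c$ {\em independent of $\eps$}.

Use coordinates $(t,y)\in E^-(x)\times T$, where $T=E^-(x)^\perp$. Stable pieces are almost flat graphs $y=\gamma(t)$, and on their union $dm=J(\gamma,t)\,dt\,d\nu(\gamma)$. Here $J(\gamma,0)=1$, and $J$ is comparable to $1$ and has the regularity given by Lemma \ref{lem.stable}. By Fubini's theorem and continuity, each map $\gamma\mapsto\gamma(t)$ sends $\nu$ to at most $C$ times Lebesgue measure.

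\step{Step 2: nearby orbits} Let $z$ lie on a stable piece. Let $H^0=V_p(z)\cap T$, and let $H^+$ be its orthogonal complement in $T$. Let $N=V_{p'}(z)\cap T$, where $p'$ is the number of exponents larger than $\chi^+$. Put $N^+=N\cap H^+\ne0$, so that $N=H^0\oplus N^+$.

By Lemma \ref{lem.filtration} and volume preservation, the splitting $Dg^iH^+\oplus V_p(z_i)$ has angle at least $\delta^{K\eps}$ for $i\le n_0$. Up to factors $\delta^{-K\eps}$, the first space contracts backward at rate $\chi^+$, and the second does not expand forward. Solve the first component of the orbit equation backward and the second forward. By the contraction principle, the orbits that start in $z+T$ and remain $\delta^{-K\eps}r_*$-close to $z_0,\dots,z_{n_0}$ are parametrized by their initial $H^0$-component $w$ and their final $Dg^{n_0}H^+$-component $U$. The same argument with weights $e^{\chi^+i}$ bounds the distance between two of them at time $i$ by
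\begin{equation}\label{eq.bvp}
\delta^{-K\eps}\big(|w-w'|+Re^{\chi^+i}|U-U'|\big).
\end{equation}
Derivatives agree with those of the linearized problem up to a relative error $\delta^{-K\eps}r_*$. The Jacobian of the initial point with respect to $(w,U)$ is $\delta^{O(\eps)}e^{-\Lambda_pn_0}$, by telescoping in $\bigwedge^p$.

Apply \eqref{eq.bvp} at time $n_1$ together with Lemma \ref{lem.filtration}. For $|w|\lesssim R$, this shows that the initial point is
\begin{equation}\label{eq.initial}
z+w+u(U)+O(\delta^{1+\beta}),\qquad u(U)\in N^+,\quad|u(U)|\le R .
\end{equation}
Since $\|Dg^{n_0}|N^+\|\le\delta^{-K\eps}/R$, the map $u$ is an almost linear submersion with singular values at least $\delta^{K\eps}R$. So, for uniformly distributed $U$, the law of $u(U)$ has density $\lesssim R^{-\dim N^+}$.

\step{Step 3: sliding along pieces} Let $z,\tilde z$ lie on one piece and $y,\tilde y$ on another. Suppose that $\Delta=y-z$ and $\tilde\Delta=\tilde y-\tilde z$ lie in $T$, and $|\Delta|\lesssim R$. For $i\le n'$, where $n_1\le n'\le2n_0$, suppose that
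$$d(z_i,y_i)\le\upsilon_i\le\delta^{-K\eps}r_*,\qquad d(z_i,\tilde z_i)+d(y_i,\tilde y_i)\le\sigma_i .$$
One can always take $\sigma_i=\delta^{-K\eps}re^{-\chi^-i}$. Near $z_i$, use coordinates in which its local stable manifold is $\{\mathsf c=0\}$, and put $e_i=\mathsf c(\tilde y_i)-\mathsf c(y_i)$. As $\{\mathsf c=0\}$ is invariant,
$$e_{i+1}=A_ie_i+O\big(\delta^{-K\eps}(r_*|e_i|+\upsilon_i\sigma_i)\big),$$
where $A_i$ is the action of $Dg$ on $TM/E^-$. Products of the $A_i^{-1}$ are at most $\delta^{-K\eps}$. Solving backward,
\begin{equation}\label{eq.slide}
|e_j|\le\delta^{-K\eps}\Big(\sum_{j\le i<n'}\upsilon_i\sigma_i+\sigma_{n'}\Big).
\end{equation}
We may take $e_0=\tilde\Delta-\Delta$. Define $H:T\to T$ by $Dg^{n_1}(\tilde z)Hv\equiv Dg^{n_1}(z)v$ modulo $E^-(\tilde z_{n_1})$. Linearizing up to time $n_1$, we find that
\begin{equation}\label{eq.slide2}
\operatorname{dist}\big(Dg^{n_1}(\tilde z)(\tilde\Delta-H\Delta),E^-\big)\lesssim\sum_{n_1\le i<n'}\upsilon_i\sigma_i+\sigma_{n'}+\delta^{3/2}.
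\end{equation}
The same bound follows for $|\tilde\Delta-H\Delta|$. Since $\chi^+\le\chi^-$, a telescoping sum shows that $H$ is $\delta^{-K\eps}r$-close to the identity on $N$.

\step{Step 4: cells} For $z$ on a piece and $\lambda>0$, let $\mathcal C(z,\lambda)$ be the set of $y\in z+T$ with $|y-z|\le\lambda R$ and $d(y_i,z_i)\le\lambda r_*$ for $i\le n_0$. For fixed $\lambda$, Step 2 shows that its volume is $\delta^{O(\eps)}\mathsf v$, where $\mathsf v=R^qe^{-\Lambda_pn_0}$. For its points we can take $\upsilon_i=\delta^{-K\eps}Re^{\chi^+i}$. Then \eqref{eq.slide} gives $|\tilde\Delta-\Delta|\le R/100$.

Choose a maximal family of pieces $\gamma_\alpha$ such that the points $z^\alpha_t=(t,\gamma_\alpha(t))$ satisfy $z_0^{\alpha'}\notin\mathcal C(z^\alpha_0,1)$ for $\alpha\ne\alpha'$. Partition the pieces into {\em cells} $Y_\alpha$ whose members meet $\mathcal C(z_0^\alpha,1)$. For every $t$, the members of $Y_\alpha$ meet $\mathcal C(z^\alpha_t,2)$, and the sets $\mathcal C(z_t^\alpha,\frac1{10})$ are disjoint.

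Fix $R_1\lesssim R$ large enough for all the vectors below. Let $\mathsf M_\alpha(t)^2$ be the mean of $a^2$ on $B(z^\alpha_{t'},R_1)$, averaged over $|t'-t|\le2\delta^{1/2}$. Disjointness gives $\sum_\alpha\mathsf v\int\mathsf M_\alpha^2\,dt\lesssim1$. Also $\int b^2d\nu\lesssim1$. So it suffices to bound the contribution of $Y_\alpha$ by
\begin{equation}\label{eq.cell}
\delta^c\Big(\int_{Y_\alpha}b^2d\nu\Big)^{1/2}\Big(\mathsf v\int\mathsf M_\alpha^2\,dt\Big)^{1/2}.
\end{equation}

Drop the index $\alpha$. We may choose the reference pieces outside a $\nu$-null set. Then $dt$ disintegrates along the strong stable leaves in the reference piece, with densities of bounded distortion. We prove \eqref{eq.cell} with $t$ restricted to one such leaf, and we use the notation of Step 2 at a point $z$ of that leaf.

A member of the cell has coordinates $(w,U)$, and passes through $z_t+\Delta(t)$ with $\Delta(t)\in T$. Let $H_t$ be the map $H$ for $\tilde z=z_t$. The functions $\Delta/R$ and $H_t|N$ are bounded. In the variable $t/r$, their derivatives of any fixed order are at most $\delta^{-2}$, if the neighborhood of $f$ is taken in a sufficiently high $C^k$ topology. By interpolation, their derivatives of the orders needed in Lemmas \ref{lem.rough1} and \ref{lem.rough2} are $\lesssim1$. We claim that
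\begin{equation}\label{eq.Delta}
\Delta(t)=H_t(w+u(U))+P_U(t)+O(\delta^{1+\beta}).
\end{equation}
Here $P_U=0$ if $\chi^+<\chi^s$. In the resonant case $P_U(t)\in E^{cs}(z_t)$, and $P_U$ and its derivatives are $\lesssim R$.

Indeed, we can take $\sigma_i\lesssim e^{-\chi^sn_1-\chi^-(i-n_1)}$ for $i\ge n_1$. With $n'=n_0$, the right side of \eqref{eq.slide2} is then $\lesssim Re^{-(\chi^s-\chi^+)n_1}$. Together with \eqref{eq.initial}, this proves the claim if $\chi^+<\chi^s$.

In the resonant case the right side is $\lesssim R$. So, by Lemma \ref{lem.filtration}, the remainder $\Delta(t)-H_t(w+u(U))$ is $\delta^{1+\beta}$-close to $V_p(z_t)$. To see that it hardly depends on $w$, apply \eqref{eq.slide2} to two members with the same $U$, with $n'=n_0+n_1$. By \eqref{eq.bvp}, $\upsilon_i\lesssim R$ for $i\le n_0$, and $\upsilon_i\lesssim Re^{Ln_1}$ afterwards. The right side is now $\lesssim Re^{-\chi^-n_1}$. The map $H$ of either member is $\delta^{1/2}$-close to $H_t$. This proves the claim. In the resonant case we also change $H_t|H^0$ by $O(\delta^\beta)$, by projection, so that $H_tH^0\subset E^{cs}(z_t)$.

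\step{Step 5: reduction to an oscillatory integral} Let $\check\vartheta(x)=\vartheta(-x)$. The contribution of the cell is
$$\int b(\gamma)\int\varphi J\cdot(\check\vartheta_\delta*a)(z_t+\Delta(t))\,dt\,d\nu(\gamma).$$
Errors of size $\delta^\beta\mathsf M(t)$ in the inner integrand are harmless for \eqref{eq.cell}. So we may evaluate $\varphi J$ on the reference piece. At scale $\delta^{1/2}$ in $t$, both $\varphi J$ and $\Delta/\delta$ are almost constant. Hence, before restricting to a leaf, we may replace the last factor by $A_t(\Delta(t))$, where $A_t(v)$ is a smooth average of $(\check\vartheta_\delta*a)(z_{t'}+v)$ over $|t'-t|\le\delta^{1/2}$.

For unit vectors $e$ in $E^+(z_t)$ or in $E^-(z_t)$, and $|v|\le R_1/2$, we have
\begin{equation}\label{eq.invariance}
|\delta\,DA_t(v)e|\le\delta^\beta\mathsf M(t).
\end{equation}
For $E^-$, integrate by parts in $t'$. For $E^+$, note that $a$ is constant on unstable pieces and zero elsewhere. At scale $\delta$ these pieces are flat, parallel to $E^+(z_t)$ and of constant density, up to errors $\delta^\beta$. And $D\check\vartheta\cdot e$ has integral zero on every translate of $E^+(z_t)$.

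Write $\check\vartheta=\sum_i\partial\vartheta_i/\partial x_i$ with $\vartheta_i$ compactly supported. Then $A_t=\delta\sum_i\partial A^i_t/\partial v_i$, and each $A_t^i$ also satisfies \eqref{eq.invariance}. If $q=0$, this gives $|A_t|\le\delta^\beta\mathsf M(t)$ and the proof is complete.

If $q>0$, let $\pi_t:\R^d\to H^0$ be the linear map with kernel $E^+(z_t)\oplus E^-(z_t)$ such that $\pi_tH_t$ is the identity on $H^0$. Then $\|\pi_t\|\lesssim1$. Let $\tilde A_t$ be the function $w\mapsto A_t(H_tw)$ on $H^0$, cut off smoothly at a scale comparable to $R_1$. By \eqref{eq.Delta} and \eqref{eq.invariance}, we may replace $A_t(\Delta(t))$ by
$$\tilde A_t\big(w+\pi_t(H_tu(U)+P_U(t))\big).$$
By \eqref{eq.invariance}, mean squares over $H_tH^0$ are controlled by mean squares over balls of $\R^d$. So the analogues of $\tilde A_t$ for $A_t$, $A^i_t$ and $\delta DA_t$ all have norm $\lesssim\mathsf M(t)$ in $L^2(R^{-q}dw)$. Up to harmless errors, $\tilde A_t$ is $\delta$ times a sum of derivatives along $H^0$ of such functions. Hence its frequencies $\xi$ outside the range
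$$\delta^{-\kappa/2}\le B:=R|\xi|\le\delta^{-3\kappa/2}$$
have norm $\lesssim\delta^{\kappa/2}\mathsf M(t)$, and can be dropped.

On the cell, $\nu\lesssim\mathsf v$ times normalized Lebesgue measure in $(w,U)$. Apply Plancherel's theorem in $w$. It remains to show, for each such $\xi$, that the operator with kernel $e^{i\Phi(U,t)}$, where
$$\Phi(U,t)=Y(t)u(U)+\xi\pi_tP_U(t),\qquad Y(t)=\xi\pi_tH_t|N^+,$$
has norm at most $\delta^c$ for the normalized measures in $U$ and $t$. We need only those $t$ for which $z_t$ is $\delta^{1/3}$-close to an unstable piece, since $A_t=0$ for the others. The fourth power of the norm is at most
\begin{equation}\label{eq.box}
\E_{U,U'}\big|\E_t\,e^{i\Phi(U,t)-i\Phi(U',t)}\big|^2 .
\end{equation}
By Step 2, the law of $u(U)-u(U')$ has a majorant of integral $\lesssim1$ whose Fourier transform is supported in the ball of radius $1/R$.

\begin{case}
$\chi^+<\chi^s$.

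Then $P_U=0$, and \eqref{eq.box} is $\lesssim$ the measure of the pairs $(t,t')$ with $|Y(t)-Y(t')|\le1/R$. Fix $t'$, and take a $q$-dimensional subspace $N'\subset N$ in the kernel of $\xi\pi_{t'}H_{t'}$. For $t$ as above, the covector $\xi\pi_t$ is $O(1/R)$ on $H_tN'$, vanishes on $E^+\oplus E^-$, and has norm at least $|\xi|/2$. So
$$|H_tN'\wedge E^-(z_t)\wedge E^+(z_t)|\le C/B\le C\delta^{\kappa/2}.$$
The section $H_tN'\wedge E^-(z_t)$ is admissible on discs of radius $\delta^{O(\eps)}$. By Lemma \ref{lem.rough1}, these $t$ have measure $\lesssim\delta^{c_1\kappa}$.
\end{case}

\begin{case}
Resonance.

Here we keep all values of $t$. Let $j=\lceil2K_0\rceil$, and cut the leaf into smooth segments of length $\ell=B^{-2/j}$. The restriction of $\pi_t$ to $E^{cs}(z_t)$ does not involve $E^u$, so $\xi\pi_tP_U(t)$ is smooth in $t$. On each segment it differs by $\lesssim1/B$ from a polynomial of degree less than $j$. Applying the Cauchy--Schwarz inequality $j$ times (Weyl differencing) removes this polynomial. So the $2^j$-th power of the inner average in \eqref{eq.box}, taken over one segment, is bounded up to a small error by a constant times
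$$\int e^{i\,\partial_{h_1}\cdots\partial_{h_j}Y(x)\,(u(U)-u(U'))}\,dx\,dh .$$
The integral is over the configurations contained in the segment, rescaled to $[0,1]$, and it is nonnegative for every value of $u(U)-u(U')$. Integrating against the majorant, we are left with the measure of the set where $|\partial_{h_1}\cdots\partial_{h_j}Y\cdot u_1|\le1/R$, for a fixed unit vector $u_1\in N^+$.

Now $Y(t)u_1$ is the value of $\xi\pi_t$ on the projection of $H_tu_1$ to $E^{cs}$ along $E^u$. This is an affine function of $E^u(z_t)$, with smooth coefficients $\lesssim|\xi|$ and linear part of norm at least $\delta^{O(\eps)}|\xi|$. Lemma \ref{lem.rough2}, with $\tau=1/B$, bounds the measure by $B^{-c}$.
\end{case}

In both cases the gain is $\delta^{c\kappa}$ with $c$ independent of $\eps$. For small $\eps$ it absorbs all the factors $\delta^{-O(\eps)}$. This proves \eqref{eq.cell}.
\end{proof}

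\subsection{Renewal}

\begin{proof}[Proof of Theorem \ref{teo.criterion}]
We first show that $f$ is mixing. Approximate a unit eigenfunction $\phi$ of $f$ by smooth functions, and let $l,l'\to\infty$ in Proposition \ref{prop.bilinear}. We get $\|S_\delta\phi\|\ge\frac12$ for a fixed small $\delta$. As $S_\delta$ is compact, the group of eigenvalues is finite. All powers of $f$ are ergodic, so $f$ is weakly mixing. Thus, for $F$ of mean zero and any $\delta$, there are arbitrarily large $l$ with $S_\delta^*(F\circ f^{-l})$ arbitrarily small. Letting $l'\to\infty$ in the proposition proves mixing.

Now put $|\phi|_t=\sup_{F\in\cF_t}|\langle\phi,F\rangle|$ and $\mathsf U\phi=\phi\circ g$. Let $S^s=S_{e^{-n}}$ with $n=\lfloor s/(d+2)\rfloor$. Then $S^s\phi\in C|\phi|_s\cF_s$. There is an integer $D\ge2$ such that $(1-S^s)^*\mathsf U^{-L_*t}\cF_t\subset C\cF_{Dt}$. We take $L_*$ and $t$ to be integers.

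Fix $\psi\in\cF_1$ of mean zero, and let $\phi_n=\mathsf U^n\psi$ and $L'=4L_*D$. For suitable $\eta>0$ and $A\ge1$, we prove by induction on $n$ that
\begin{equation}\label{eq.induction}
|\phi_n|_t\le Ae^{\eta(t-n/L')}\qquad\text{for all }t\ge1 .
\end{equation}
This implies \eqref{eq.mixing}. It is trivial if $n<L't$.

For $s\le t$, put $\omega_n(t,s)=|\mathsf U^{L_*t}(1-S^s)\phi_{n-L_*t}|_t$. By Proposition \ref{prop.bilinear}, $\omega_n(t,s)\le Ce^{-cs}$ when $n\ge2L_*t$. Insert $1=S^t+(1-S^t)$ at time $n'=n-L_*t-L_*Dt$. The proposition also gives
$$\omega_n(t,s)\le Ce^{-cs}|\phi_{n'}|_t+C\omega_{n-L_*t}(Dt,t).$$
Let $n\ge L't$. Iterate this inequality along $t_i=D^it$, up to the last $i$ with $4L_*t_i\le n$, and use the first bound there. If $\eta\le c/4D$, the induction hypothesis yields
\begin{equation}\label{eq.omega}
\omega_n(t,s)\le CAe^{-\eta n/L'}e^{-cs/2+2\eta t},
\end{equation}
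with $C$ independent of $\eta$. Moreover
\begin{equation}\label{eq.split}
|\phi_n|_t\le C|\phi_{n-L_*t}|_s+\omega_n(t,s).
\end{equation}
With $s=\lfloor t/2\rfloor$, these give $|\phi_n|_t\le CAe^{-\eta n/L'}e^{3\eta t/4}$. So there is $C_*$, independent of $\eta$, such that \eqref{eq.induction} holds for $t\ge t_*:=C_*/\eta$.

It remains to show that $|\phi_n|_{t_*}\le Ae^{-\eta n/L'}$. With $A=e^{2C_*}$, this is trivial for $n\le2L't_*$. Otherwise let $l=L_*t_*$, and split twice as in \eqref{eq.split}, with a fixed $s$. By \eqref{eq.omega},
$$|\phi_n|_{t_*}\le C|\mathsf U^lS^s\phi_{n-2l}|_s+CAe^{-\eta n/L'}e^{-cs/2+3C_*}.$$
The mean of $S^s\phi_{n-2l}$ is at most $Ce^{-s/(d+2)}|\phi_{n-2l}|_s$. So the first term is at most $C(e^{-s/(d+2)}+\varsigma)|\phi_{n-2l}|_{t_*}$, where $\varsigma$ is the largest correlation at time $l$ between two elements of $\cF_s$. Choose $s$ large. Then choose $t_*$ so large that $\varsigma$ is small for $f$, and hence for all $g$ near $f$. This fixes $\eta$ and closes the induction.
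\end{proof}

\section{Proof of Theorem \ref{teo.main}}\label{section.generic}

We show that the hypotheses of Theorem \ref{teo.criterion} hold for a residual set of $C^\infty$ diffeomorphisms in $\U$. Together with \cite{DKRH}, this proves Theorem \ref{teo.main}. By symmetry it suffices to treat the conditions on $f$, and not those on $f^{-1}$. In this section $K$ and $\beta$ depend only on $\U$.

\subsection{Returns}
A curve $\gamma:[0,1]\to M$ tangent to the unstable cone is {\em straight of length $\ell$} if $|\gamma'(0)|=\ell$ and $\|D^i\gamma\|\le\alpha\ell$ for $2\le i\le k_*$. Here $k_*$ is a large integer depending only on $\U$. Let $\V\subset\U$ be $C^{k_*}$-bounded.

\begin{lemma}\label{lem.returns}
There is $c>0$ such that the following holds for small $\rho$, with $\varrho=\rho^c$. Let $G_n=g_n\circ\dots\circ g_1$ with $g_i\in\V$, and let $\gamma$ be straight of length $r\le\rho$. If $n\ge K\log(1/r)$, $0\le i<n$ and $z\in M$, then each of the conditions
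$$d(G_n\gamma(t),z)\le\rho^{0.9},\qquad d(G_n\gamma(t),G_i\gamma(t))\le\rho^{0.9}$$
holds on a set of parameters $t$ of measure at most $n\varrho$.
\end{lemma}

\begin{proof}
Apply $\lfloor\log(1/\ell)/20L\rfloor$ maps to a straight curve of length $\ell\le\rho^{1/2}$. The image has derivatives at most $1$ up to order $k_*$, and speed at least $\ell^{1-3\beta}$, with $\beta\le\frac1{10}$. Cut it into parameter intervals of length $\ell^\beta$. If $k_*\ge4/\beta$, the rescaled velocity on each is $\ell^4$-close to a polynomial. By the Remez inequality, outside a proportion $\ell^c$ the speed is at least $\ell^{\beta/2}$ times the $C^{k_*-1}$ norm of the velocity. Cut again with ratio $\ell^\beta$, and keep the pieces containing such a point. They are straight, of length at least $\ell^{1-\beta}$. Subdivide those longer than $\rho^{1/2}$, and repeat.

After time $K\log(1/r)$, the pieces that were kept have length comparable to $\rho^{1/2}$. One last, shorter stage leaves straight pieces of length at least $\rho^{3/4}$ at time $n$. The discarded measure is at most $n\rho^c$. On a straight piece chords and arcs are almost equal, so $G_iG_n^{-1}$ contracts distances uniformly there. Hence either condition defines a subset of diameter $O(\rho^{0.9})$.
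\end{proof}

\subsection{Random perturbations}
Fix $k_0\ge k_*$ and a small $\rho$, and put $\eta=\rho^{k_0+2}$. Let $\{c_i\}$ be a maximal $\rho$-separated set. Let $\omega_i=(b_i,B_i)$ be independent and uniform on the product of the $\eta$-balls of $\R^d$ and $\mathfrak{sl}_d$. In a chart, take the divergence-free field $b_i+B_i(x-c_i)$ on $B(c_i,2\rho)$. Extend it to one supported in $B(c_i,3\rho)$ by cutting off a primitive of its flux form. Let $h_\omega$ be the composition of the time-one maps of these fields, in a fixed order. Boundedly many of them act near any point, so $h_\omega$ is $O(\rho)$-close to the identity in $C^{k_0+1}$.

We consider $g_\omega=F\circ h_\omega\circ F'\in\V$, where $F$ and $F'$ are fixed and $F'$ is close to the identity. The $1$-jet of $g_\omega$ at $x$ depends only on the $\omega_i$ with $i$ in the set $I(x)=\{i:d(F'x,c_i)<4\rho\}$, which has bounded cardinality. The point $g_\omega x$ is $C\eta$-close to $g_0x$.

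Given $v\in\bigwedge^jT_xM$ and a sequence of maps, the {\em record} of $v$ consists of $v$ and of the $1$-jets of the maps along the orbit of $x$. The {\em annealed} record uses a new independent copy of $g_\omega$ at each step.

\begin{lemma}\label{lem.sampling}
Let $w$ be a section along a straight curve $\gamma$ of length $r\le\rho$, and let $K\log(1/r)\le n_1<N\le\varrho^{-1/100}$. Let $\Psi$, with $|\Psi|\le1$, be a function of records of length $N-n_1$ whose annealed expectation is at most $\mu$ for every $v$. Let $\Psi_\omega(t)$ be its value on the $g_\omega$-record of $Dg_\omega^{n_1}w(t)$. Then $\int_0^1\Psi_\omega\,dt\le\mu+\varrho^{1/10}$, except with probability $\exp(-\varrho^{-1/10})$.
\end{lemma}

\begin{proof}
Choose $H=\lfloor\varrho^{-1/2}\rfloor$ independent parameters $t_i$. Follow their orbits up to time $N$, one after another, revealing the coordinates of $\omega$ as they are needed. A step that uses only unrevealed coordinates has the annealed law. This can fail at a time $n\ge n_1$ only if the orbit comes $C\rho$-close to a point visited earlier. For each fixed $\omega$ and fixed earlier orbits, Lemma \ref{lem.returns} bounds the probability of this by $HN^3\varrho$.

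So the expectation of $\Psi_\omega(t_i)$, given the earlier orbits and the coordinates they revealed, is at most $\mu+\varrho^{2/5}$. By Azuma's inequality, the sample mean exceeds $\mu+\frac12\varrho^{1/10}$ with probability at most $\exp(-c\varrho^{-3/10})$. On the other hand, for an $\omega$ violating the conclusion, it does so with conditional probability at least $\frac12$.
\end{proof}

Let $\mathsf U\phi=\phi\circ g_\omega$ and $\cK=\E\,\mathsf U$. Let $\Delta_m$ be the Laplacian associated with $m$, and let $\Pi$ be the spectral projection of $\sqrt{-\Delta_m}$ on $[0,\eta^{-2}]$. Put $n_*=\lceil C\log(1/\rho)\rceil$ with $C$ large.

\begin{lemma}\label{lem.decoupling}
Except with probability $\varrho^{1/20}$, for all $2n_*\le n\le\varrho^{-1/100}$,
$$\|\Pi(\mathsf U^n-\mathsf U^{n_*}\cK^{n-2n_*}\mathsf U^{n_*})\Pi\|\le\varrho^{1/10}.$$
\end{lemma}

\begin{proof}
Telescope, and write powers of $\cK$ as averages over independent copies of $g_\omega$, which we then fix. By Markov's inequality, it suffices to show that $\E\|\mathsf A^*(\mathsf U-\cK)\mathsf B\|\le\varrho^{1/5}$. Here $\mathsf A\phi=(\Pi\phi)\circ G^{-1}$ and $\mathsf B\phi=(\Pi\phi)\circ G'$. Each of $G,G'$ is a composition of between $n_*$ and $n$ maps, each equal to $g_\omega$ or to a fixed element of $\V$.

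A unit vector $\phi$ in the range of $\Pi$ has $C^1$ norm at most $\rho^{-C}$. So $|\phi|^2m$ is at most $C$ times an average of measures on straight curves of length $\rho^C$, which can be taken tangent to either cone. By Lemma \ref{lem.returns}, $\|1_Q\mathsf A\|^2$ and $\|1_Q\mathsf B\|^2$ are at most $Cn\varrho$ for sets $Q$ of diameter $O(\rho)$.

Set $\mathsf A\phi(x)=0$ if an earlier point of the orbit segment ending at $x$ is $C\rho$-close to $x$. Set $\mathsf B\phi(y)=0$ if a point of the segment starting at $y$ is $C\rho$-close to $g_0^{-1}y$. This changes $\mathsf A^*(\mathsf U-\cK)\mathsf B$ by at most $Cn\varrho^{1/2}$. For the first change, apply Lemma \ref{lem.returns} backward from the far end of $G'$. For the second, apply it forward from the start of $G$.

Write $\mathsf U-\cK=\sum_iD_i$, where $D_i=\E(\mathsf U\,|\,\omega_1,\dots,\omega_i)-\E(\mathsf U\,|\,\omega_1,\dots,\omega_{i-1})$. Each $D_i$ is a difference of doubly stochastic operators, and $D_i=1_{Q_i}D_i1_{Q_i'}$ for two families of sets of diameter $O(\rho)$ with bounded overlap. It depends only on $\omega_i$ and on boundedly many neighboring coordinates.

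Let $J$ be a random set containing each index independently with probability $\pi=\varrho^{1/4}$. Let $\mathsf A_J$ and $\mathsf B_J$ be obtained by deleting the orbits that use a coordinate in $J$. These operators do not depend on those coordinates. Let $X_J$ be the sum of the $X_i=\mathsf A_J^*D_i\mathsf B_J$ over the $i\in J$ with no other neighbor in $J$. Given $J$ and the coordinates outside $J$, the $X_i$ are independent and centered, and
$$\Big\|\sum X_iX_i^*\Big\|+\Big\|\sum X_i^*X_i\Big\|\le Cn\varrho .$$
The matrix Khintchine inequality \cite[Theorem 4.1.1]{Tro}, after symmetrization, bounds $\E\|X_J\|$ by the square root of this quantity times $C\sqrt{\log\operatorname{rank}\Pi}$. So $\E\|X_J\|\le C(n\varrho\log\frac1\rho)^{1/2}$.

Finally, consider an orbit contributing to $\mathsf A^*D_i\mathsf B$. It uses at most $Cn$ other indices, and does not use $i$ again because returns were deleted. So it contributes to $X_J$ with probability $\pi(1-O(n\pi))$. Therefore $\|\pi^{-1}\E_JX_J-\mathsf A^*(\mathsf U-\cK)\mathsf B\|\le Cn\pi$. The three bounds together give the claim.
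\end{proof}

\subsection{Genericity of the hypotheses}

\begin{proposition}
A generic $C^\infty$ diffeomorphism in $\U$ has no slow sections.
\end{proposition}

\begin{proof}
Condition \eqref{eq.slow} is open. So it suffices to show, for $f$ smooth, $k$ large and $k_0$ arbitrary, that it holds for some $g_\omega=f\circ h_\omega$ when $N$ is large and $\rho=e^{-\sqrt N}$. Put $r=e^{-N/\sqrt k}$ and $n_1=\lceil K\log(1/r)\rceil<N$. Let $\Psi$ be the indicator of the event $|Av|\le r\|\bigwedge^jA\|\,|v|$, where $A$ is the product of the derivatives in the record.

To estimate its annealed probability, choose $i$ with $x\in B(c_i,\rho)$. Condition on all variables except $\omega_i$ at the first step. The pair formed by the next point and by $B_i$ has density at most $\rho^{-C}$, and the later derivatives depend only on that point. Given the point, the event implies $|\zeta(\bigwedge^je^{B_i}v')|\le Cr$ for a certain unit covector $\zeta$ and unit vector $v'$. The representation $\bigwedge^j$ of $SL_d(\R)$ is irreducible. So these functions of $B_i$ form a compact family of nonzero analytic functions in a finite-dimensional space, and their sublevel sets have measure at most $Cr^c$. The annealed probability is thus at most $\rho^{-C}r^c\le\varrho$.

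Apply Lemma \ref{lem.sampling} to an $e^{-10LN}$-dense set of pairs $(\sigma,w)$. It has $e^{O(N)}$ elements, so some $\omega$ works for all of them. By the Remez inequality, $|w|\ge r$ outside a set of measure $Cr^{1/k}$. Where $|w|\ge r$ and $\Psi_\omega=0$, we have $|Dg_\omega^Nw|\ge r^2e^{-2Ln_1}\|\bigwedge^jDg_\omega^N\|$. This gives \eqref{eq.slow} for all pairs, with a constant $A$ that depends only on $\U$.
\end{proof}

\begin{proposition}
For a generic $C^\infty$ diffeomorphism in $\U$, all powers are ergodic and $m$ is the only $u$-Gibbs measure.
\end{proposition}

\begin{proof}
Both properties are countable intersections of $C^2$-open conditions. So, given a smooth $f$ and a large $k_0$, it suffices to prove them for some $C^{k_0}$-limit $g$ of smooth diffeomorphisms that are $C^{k_0}$-close to $f$. Let $h_l$ be independent perturbations at the scales $\rho_l=2^{-l}$, and let $g=f\circ h_{l_0}\circ h_{l_0+1}\circ\cdots$ with $l_0$ large. Conditioned on the other scales, $g$ has the form $g_\omega$ at scale $l$. We add the index $l$ to the corresponding objects. By the Borel--Cantelli lemma, almost surely Lemma \ref{lem.decoupling} applies for all large $l$.

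Fix a root of unity $z$. From now on, write $\mathsf U$ and $\cK_l$ for $z\mathsf U$ and $z\cK_l$. Let $P$ be the orthogonal projection on $\ker(\mathsf U-1)$.

\step{The range of $P$ has finite dimension} Put $|\phi|_\eta=\|\min(1,\eta\sqrt{-\Delta_m})\phi\|$. Its square is comparable to the mean square difference of $\phi$ over pairs of points at distance at most $c\eta$, for any fixed $c$. We have
\begin{equation}\label{eq.dirichlet}
\cE_l(\phi):=\operatorname{Re}\langle(1-\cK_l)\phi,\phi\rangle=\tfrac12\E\|\phi-z\phi\circ g_\omega\|^2\asymp\|\mathsf U\phi-\phi\|^2+|\phi|_{\eta_l}^2 .
\end{equation}
Indeed, $g_\omega x$ has density at most $C\eta_l^{-d}$ on $B(gx,C\eta_l)$. Conversely, resampling one $b_i$ spreads $g_\omega x$ over a ball of radius $c\eta_l$, so $|\phi|^2_{\eta_l}\le C\cE_l(\phi)$.

Let $A_T$ and $M_T$ be the averages of the first $T$ powers of $\mathsf U$ and of $\cK_l$. Since $\|(1-\cK_l)M_T\|\le2/T$, \eqref{eq.dirichlet} shows that $(\mathsf U-1)M_T$, $M_T(\mathsf U-1)$ and $\Pi_lM_T$ have norm $O(T^{-1/2})$. Here $\Pi_l$ is the spectral projection on the band $(1/\eta_l,1/\eta_{l+1}]$. Lemma \ref{lem.decoupling} then gives $\|\Pi_lA_T\Pi_l\|\le ClT^{-1/2}$ for $T\le\varrho_l^{-1/100}$. As $A_T^*A_T=T^{-2}\sum_{t\le T}(tA_t+tA_t^*-1)$, the same bound holds for $\|\Pi_lA_T\|^2$. Hence
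\begin{equation}\label{eq.bands}
\|\Pi_l\phi\|\le Cl^{1/2}T^{-1/4}\|\phi\|+T\|\mathsf U\phi-\phi\|\qquad(T\le\varrho_l^{-1/100}).
\end{equation}
So $|P\phi|_{\eta_l}\le C2^{-cl}\|\phi\|$, and $P$ has finite rank.

Moreover $\cE_l(\phi)\ge l^{-30}\|\phi\|^2$ on $\ker P$ for large $l$. Otherwise, by \eqref{eq.dirichlet} and by \eqref{eq.bands} in each band $j<l$ with $T=j^{10}$, a sequence of unit counterexamples would be precompact. Its limit would lie both in the kernel and in the range of $P$.

\step{The annealed averages stabilize} Let $\cL=\cK_l-1$. By \eqref{eq.dirichlet}, $\cL P$ and $P\cL$ have norm $O(2^{-cl})$. Differentiating $\|(1-P)e^{t\cL}\phi\|^2$ and using the gap just found, we get $\|\cL e^{t\cL}\|\le2^{-cl}$ for $t\ge l^{32}$. So, for a fixed large $j$, $\|\cL^je^{t\cL}\|\le\eta_l^{d+1}$ for $t\ge l^{33}$.

The operator $\cK_l$ maps $L^2$ to $L^\infty$ with norm at most $C\eta_l^{-d}$. Hence $\|\cL^je^{t\cL}\psi\|_\infty\le C\eta_l$ for $|\psi|\le1$ and $t\ge t_0:=2l^{33}$. The Landau--Kolmogorov inequality in $t$ gives
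\begin{equation}\label{eq.annealed}
\|\cL e^{t_0\cL}\psi\|_\infty\le C\eta_l^{1/j}.
\end{equation}

\step{Averages over unstable plaques converge uniformly} Let $\psi$ be smooth with $|\psi|\le\frac12$. Put
$$\psi_t=e^{t(\mathsf U-1)}\psi=\sum_n\mathsf p_t(n)\mathsf U^n\psi,$$
where the $\mathsf p_t(n)$ are Poisson weights. Let $T=l^{40}$, $t,t'\in[T,2T]$ and $n_1=\lfloor T/2\rfloor$. Up to $e^{-cT}$, only the terms with $n_1\le n<3T$ matter. Since $\mathsf p_t=\mathsf p_{t-t_0}*\mathsf p_{t_0}$, \eqref{eq.annealed} shows that $\sum_{n\ge n_1}\mathsf p_t(n)\cK_l^{n-n_1}\psi$ is uniformly $2^{-cl}$-close to $e^{t_0\cL}\psi$, whatever $t$ is.

Apply Lemma \ref{lem.sampling} to the real and imaginary parts of $\pm(\psi_t-\psi_{t'})$, truncated as above. Do so for an $e^{-4LT}$-dense set of times $t,t'$ and of polynomial curves of degree $k_0$ and radius $r=e^{-T/3K}$. There are $e^{O(T)}$ choices. So almost surely, for large $l$, the average of $\psi_t-\psi_{t'}$ over each such curve is $O(2^{-cl})$. If $k_0$ is large, Taylor approximation extends this to curves of radius $r$ with bounded $C^{k_0}$ norm in unstable leaves.

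Let $a_t(x)$ be the average of $\psi_t$ over the unstable plaque of $x$, parametrized as a graph over a ball of fixed radius in $E^u(x)$. Cutting the ball into segments gives $|a_t-a_{t'}|\le C2^{-cl}$. So the continuous functions $a_t$ converge uniformly as $t\to\infty$.

On the other hand, $\psi_t\to P\psi$ in $L^2$. The function $P\psi$ is invariant under a power of $g$, so it is constant on almost every unstable leaf by Hopf's argument. By absolute continuity, $\lim a_t=P\psi$ almost everywhere. The case $z=1$ shows that $g$ has finitely many ergodic components. A power of $P\psi$ is invariant, so $P\psi$ takes finitely many values. Being continuous, it is constant.

Almost surely this holds for all $z$ and for a countable family of $\psi$ with dense span. So no root of unity other than $1$ is an eigenvalue, and all powers of $g$ are ergodic. For $z=1$ we get $a_t\to\int\psi\,dm$ uniformly. An ergodic $u$-Gibbs measure has a plaque on which almost every point is generic for it. It therefore equals $m$.
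\end{proof}

The two propositions, applied to $f$ and to $f^{-1}$, give the hypotheses of Theorem \ref{teo.criterion} on a residual set. This completes the proof of Theorem \ref{teo.main}.

\end{document}
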